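\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{indentfirst}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Perfect matchings in co-degree regular hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that equal co-degrees force a perfect matching. That is, for every $k\geq5$ and every sufficiently large $n$ divisible by $k$, a $k$-uniform hypergraph on $n$ vertices in which all sets of size $k-1$ lie in the same positive number of edges has a perfect matching. No randomness, expansion or density is assumed. In particular, every large Steiner system $S(k-1,k,n)$ with $k\mid n$ has a parallel class. The statement is false for $k=2$ and $k=3$, and it is false for every $k$ if the co-degrees may differ by $k+1$.
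\end{abstract}

\section{Introduction}

A perfect matching of a $k$-uniform hypergraph $H$ is a partition of its vertex set into edges. Its existence requires that $k$ divide the number $n$ of vertices, and we assume this throughout. For $k\geq3$ it is NP-hard to decide whether a perfect matching exists \cite{Karp}, so one looks for simple sufficient conditions.

The best understood conditions concern \emph{co-degrees}, where the co-degree of a set of $k-1$ vertices is the number of edges containing it. K\"uhn and Osthus \cite{KO} showed that minimum co-degree $(1/2+o(1))n$ suffices, and R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} found the exact threshold. Ferber and Hirschfeld \cite{FH} carried this over to sparse hypergraphs: for $p\geq C\log n/n$, with high probability every subhypergraph of the random hypergraph $H^k_{n,p}$ with minimum co-degree $(1/2+\varepsilon)np$ has a perfect matching. Ferber and Kwan \cite{FK} treated other types of degree. These results rely on the randomness of the host, and it is natural to ask whether co-degrees alone can force a perfect matching in a sparse hypergraph.

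The basic case is that of a \emph{co-degree regular} hypergraph, in which all co-degrees equal some $\lambda\geq1$. In other words, $H$ is a $(k-1)$-$(n,k,\lambda)$ design. For $\lambda=1$ it is a Steiner system $S(k-1,k,n)$, and a perfect matching is then called a \emph{parallel class}. Keevash \cite{Keevash} proved that such systems exist for all large $n$ satisfying the divisibility conditions.

Matchings in designs have mostly been studied for Steiner triple systems. Brouwer \cite{Brouwer} conjectured in 1981 that they always have a matching missing at most four vertices. After work of Alon, Kim and Spencer \cite{AKS} and of Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY}, this was proved for large $n$ by Montgomery \cite{Montgomery}, together with the Ryser--Brualdi--Stein conjecture for large even $n$. Kwan \cite{Kwan} showed that almost all Steiner triple systems have a perfect matching, while Bryant and Horsley \cite{BH} constructed infinitely many which do not. For larger $k$, the general results that we know of come from the nibble method and leave a power of $n$ vertices uncovered (see \cite{GK,KKMO}).

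Our main result shows that from uniformity five onwards there are no large exceptions at all.

\begin{theorem}\label{main}
For every $k\geq5$ there exists $n_0$ such that the following holds for all $n\geq n_0$ divisible by $k$ and all $\lambda\geq1$. Every $k$-uniform hypergraph on $n$ vertices in which all co-degrees equal $\lambda$ contains a perfect matching.
\end{theorem}

\begin{corollary}
For $k\geq5$, every sufficiently large Steiner system $S(k-1,k,n)$ with $k\mid n$ has a parallel class.
\end{corollary}

The theorem fails for $k=2$ (take disjoint triangles) and for $k=3$ by \cite{BH}. Our proof does not cover $k=4$, which we leave open. The well-known parity construction (see \cite{KO}) shows that regularity cannot be replaced by approximate regularity, even with a bounded error.

\begin{proposition}
For every $k$ and all large $n$ there is a $k$-uniform hypergraph with no perfect matching, all of whose co-degrees lie between $n/2-k$ and $n/2+1$.
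\end{proposition}

\begin{proof}
Fix a set $A$ of odd size with $||A|-n/2|\leq1$, and take all $k$-sets which meet $A$ in an even number of vertices. No matching covers $A$. A $(k-1)$-set with $i$ vertices in $A$ has co-degree $|A|-i$ if $i$ is odd, and $n-|A|-(k-1-i)$ if $i$ is even.
\end{proof}

\section{Notation}

From now on $k\geq5$ is fixed, $n$ is large, and $H$ is as in Theorem \ref{main}, with vertex set $V$. All asymptotic notation is uniform in $H$ and $\lambda$. We put
$$\ell=\lceil\log_2n\rceil,\qquad L=\ell^{10},\qquad \varepsilon=1/(5k^2),$$
and let $J$ be the largest integer with $L^{J+2}\leq n$. The integers $1,\ldots,J$ are called \emph{levels}.

We identify a subset of $V$ with its indicator vector in $\mathbb Z^V$. A vector is \emph{balanced} if its coordinates sum to zero. A \emph{signed sum} of $s$ objects is an expression $\pm z_1\pm\cdots\pm z_s$, with repetitions allowed. On a finite abelian group, $\mu$ is the uniform probability measure, $\bar f$ is the mean of $f$, and convolution is taken with respect to $\mu$.

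Regularity has the following consequence, which we use constantly.
\begin{quote}
(U) If a uniformly random edge is put in a random order, then any $k-1$ of its coordinates form a uniformly random tuple of distinct vertices.
\end{quote}
Thus a random edge through a given set of at most $k-2$ vertices contains any other given vertex with probability $O(1/n)$. In particular, every vertex lies in an edge whose other vertices avoid any prescribed set of size $o(n)$. By a \emph{fresh} edge we mean one chosen in this way, avoiding all vertices used or forbidden so far.

For a $(k-2)$-set $Q$, define the matrix $T_Q$ by $T_Q(u,v)=1/\lambda$ if $Q\cup\{u,v\}$ is an edge, and $T_Q(u,v)=0$ otherwise. It is symmetric, and every row indexed by $V\setminus Q$ sums to $1$.

\section{Outline}

Suppose that the vertices have labels $\phi(v)$ in an abelian group, and call $\Delta(e)=\sum_{v\in e}\phi(v)-c$ the \emph{error} of the edge $e$, where $c$ is a constant. The total error of a perfect matching is determined in advance. So if most edges have no error, or a small one, there may be no perfect matching. This is the divisibility barrier of Keevash and Mycroft \cite{KM}, but in a sparse hypergraph the group can be large and the labelling can be only approximate.

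We first show that this is the only difficulty. We associate with $H$ a finite abelian group $\Gamma$ and a labelling, and build an absorber which accepts every leftover set of small error. Here ``small'' means a signed sum of few errors of edges, where an edge counts for more if it meets a small exceptional set of vertices. The idea of adapting absorption to hidden algebraic structure is due to Montgomery \cite{Montgomery}, and zero-sum absorption in a given group was developed by M\"uyesser and Pokrovskiy \cite{MP}. Our use of signed sums and cancelling pairs is in the spirit of Keevash \cite{Keevash} and of Delcourt and Postle \cite{DP}.

We then show that the edges through the exceptional vertices can produce \emph{every} total error, up to a small one. The reason is that an edge cannot repeat a vertex. If a $(k-1)$-set needs the label $y$ to be completed to an edge, and already contains a vertex labelled $y$, then it has one candidate too few. Exact regularity forces an exceptional vertex to stand in for the missing one. Sets containing several vertices with the same label need several stand-ins at once, and this gives enough different errors to apply Kneser's theorem.

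When the labelling is exact outside the exceptional set, this is a counting argument (Sections \ref{sec:small} and \ref{sec:saturated}). When it is approximate, many small errors might conceivably make up the shortfall. In Section \ref{sec:diagonal} we show that their effect cancels to first order, because the vertices of an edge play symmetric roles.

\section{Tools and Preliminary Results}

\subsection{Additive tools}

\begin{theorem}[Kneser \cite{Kneser}]\label{kneser}
Let $A_1,\ldots,A_t$ be non-empty subsets of a finite abelian group, and let $K$ be the stabilizer of $A_1+\cdots+A_t$. Then
$$|A_1+\cdots+A_t|\geq|K|+\sum_{i}\left(|A_i+K|-|K|\right).$$
\end{theorem}

A subset of an abelian group is \emph{dissociated} if its subset sums are distinct. If $B$ is a maximal dissociated subset of $A$, then every element of $A$ is a combination of elements of $B$ with coefficients in $\{0,\pm1\}$.

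\subsection{Almost perfect matchings}

We need the following special case of a theorem of Molloy and Reed \cite{MR}.

\begin{theorem}\label{molloyreed}
If $d$ is sufficiently large, then every $k$-uniform hypergraph with maximum degree at most $d$, in which every pair of vertices lies in at most $\sqrt d$ edges, is a union of at most $(1+d^{-1/(3k)})d$ matchings.
\end{theorem}

\begin{lemma}\label{nibble}
If $|Z|=o(n)$, then $H-Z$ has a matching covering all but $n^{1-1/(4k)}$ of its vertices.
\end{lemma}

\begin{proof}
Let $d$ be the degree of a vertex in $H$. For $u,v\notin Z$, possibly equal, let $A(u,v)$ be the number of edges of $H-Z$ containing $u$ and $v$, divided by $kd$. By (U), the matrix $A$ is within $o(1)$ of $\frac1kI+\frac{k-1}k\Pi$ in the $\ell_\infty$ operator norm, where $\Pi$ is the averaging matrix. The latter matrix has the bounded inverse $kI-(k-1)\Pi$, so $A\alpha=\mathbf 1$ has a solution with all $\alpha_v=1+o(1)$.

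Keep each edge $e$ of $H-Z$ independently with probability $\frac n{kd}\sum_{v\in e}\alpha_v$. Every vertex has expected degree $n$, and every pair has expected degree $O(1)$. By Chernoff's inequality, with high probability the former degrees are $n\pm n^{2/3}$ and the latter are at most $\ell$. Now take the largest matching given by Theorem \ref{molloyreed}.
\end{proof}

\subsection{Trades}

\begin{definition}
A \emph{trade} for $w\in\{0,\pm1\}^V$ is a pair of matchings with $V(M^+)-V(M^-)=w$. Its size is $|M^+|+|M^-|$, and its \emph{inner} vertices are those covered by both matchings. An \emph{absorber} for $U\subseteq V$ is a set $A$, disjoint from $U$, such that $H[A]$ and $H[A\cup U]$ both have perfect matchings.
\end{definition}

After a few vertices are deleted, every small trade can be replaced by many others. The count of closed walks in the proof follows an argument of Janzer \cite{Janzer}.

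\begin{lemma}\label{robust}
There are sets $X_1\subseteq\cdots\subseteq X_J$ with $|X_j|\leq L^{j+1}$ such that the following holds for every level $j$. If a balanced vector $w$ has a trade of size at most $2k$ in $H-X_j$, and $|Z|\leq L^j$, then $w$ has a trade of size at most $\ell^2$ in $H-X_j$ with no inner vertex in $Z$.
\end{lemma}

\begin{proof}
Start from $X=X_{j-1}$, where $X_0=\emptyset$. As long as the property fails in $H-X$, take a vector $w_i$ and a set $Z_i$ which witness this, and add to $X$ both $Z_i$ and the vertices of a trade of size at most $2k$ for $w_i$ in $H-X$. These trades are pairwise disjoint. During the first $t=\ell^5$ rounds we have $|X|\leq L^{j+1}=o(n)$, so it is enough to get a contradiction if $t$ rounds are completed. Let $X$ be the set at that moment.

\emph{Steps.} Fix $i$, and write $w_i=\sum_{p=1}^{s'}(-1)^{p-1}(a_p-b_p)$ with distinct vertices $a_p,b_p$. Let $s\in\{s',s'+1\}$ be odd. Choose independent uniform $(k-3)$-sets $Q_p\subseteq V\setminus\{a_p,b_p\}$, and put $C_p=Q_p\cup\{a_p\}$ and $C_{s+p}=Q_p\cup\{b_p\}$. If $s=s'+1$, let $C_s=C_{2s}=Q_s$ be an independent uniform $(k-2)$-set.

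A \emph{step} of index $i$ from $u_0$ to $u_{2s}$ consists of an outcome of these sets, and of vertices $u_0,\ldots,u_{2s}$ such that each $e_p=C_p\cup\{u_{p-1},u_p\}$ is an edge. Its weight is $\lambda^{-2s}/(2t)$ times the probability of the outcome. The same object read backwards is also a step, with the same weight. Since $s$ is odd, in both directions we have
\begin{equation}\label{eq:step}
e_1-e_2+\cdots-e_{2s}=u_0-u_{2s}\pm w_i.
\end{equation}
The \emph{interior} vertices of the step are $u_1,\ldots,u_{2s-1}$ and the elements of $Q_1,\ldots,Q_s$. The step is \emph{clean} if its two ends lie outside $X$, and its interior vertices are distinct, differ from the ends, and lie outside $X$.

By (U), all entries of $\mathbb E\,T_{C_p}$ are $O(1/n)$. Every proper subinterval of $\{1,\ldots,2s\}$ contains exactly one of $p$ and $s+p$ for some $p$. Averaging over that $Q_p$ first, we see that all entries of $\mathbb E[T_{C_q}\cdots T_{C_{q'}}]$ are $O(1/n)$ unless $(q,q')=(1,2s)$. This has two consequences.

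First, the clean steps have total weight at least $n/2$. Indeed, choose $u_0$ uniformly and walk according to $T_{C_1},T_{C_2},\ldots$ Given the sets $C_p$, each $u_p$ takes each value with probability at most $1/n$. So with probability $1-o(1)$ the walk does not die, and avoids $X$ and the sets $Q_p$. Two of the $u_p$, other than the two ends, coincide with probability $O(1/n)$.

Second, say that a step $\sigma$ \emph{hits} $\sigma'$ if they have the same index, or if an interior vertex of $\sigma$ is an end or an interior vertex of $\sigma'$. For any $\sigma'$, the steps from a given vertex which hit $\sigma'$ have total weight at most $1/t+O(1/n)\leq\theta:=2/t$.

\emph{A closed walk.} Let $P(u,v)$ be the total weight of clean steps from $u$ to $v$. The matrix $P$ is symmetric, has row sums at most $1$, and has an eigenvalue at least $1/2$. So $h_m=\operatorname{tr}P^{2m}\geq4^{-m}$, and as $h_0=n$, there is $1\leq m\leq\ell$ with $h_{m-1}\leq8h_m$.

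We bound the weight of the closed walks $\sigma_1,\ldots,\sigma_{2m}$ of clean steps in which $\sigma_p$ hits $\sigma_q$, for given $p\neq q$. By rotating and reversing we may assume that $p=1$ and $2\leq q\leq m+1$. Let $\sigma_1$ go from $x$ to $y$, and let $\sigma_{m+1}$ end at $z$. The walks with $P^{m-1}(z,x)\leq\theta^{-1/2}P^m(y,z)$ have weight at most
$$\theta\cdot\theta^{-1/2}\sum_{y,z}P^m(y,z)^2=\sqrt\theta\,h_m,$$
as we see by choosing $\sigma_2,\ldots,\sigma_{m+1}$ first and $\sigma_1$ next. The other walks have weight at most $\sqrt\theta\sum_{x,y,z}P(x,y)P^{m-1}(z,x)^2\leq8\sqrt\theta\,h_m$. Since $36m^2\sqrt\theta<1$, there is a closed walk in which no step hits another. Passing to a shortest closed subwalk, we may assume that its steps start at distinct vertices.

By \eqref{eq:step}, the edges of this walk form a trade for $\sum_{i\in I}\pm w_i$, where $I\neq\emptyset$, with no inner vertex in $X$. Let $i=\min I$. Adding the trades for the other $w_{i'}$ with opposite signs gives a trade of size $O(\ell)$ for $\pm w_i$. It lies in the hypergraph considered in round $i$, and has no inner vertex in $Z_i$. This contradicts the choice of $w_i$ and $Z_i$.
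\end{proof}

We fix these sets, and write $V_j=V\setminus X_j$ and $H_j=H-X_j$. Note that $|X_J|\leq n/L$.

\begin{lemma}\label{lattice}
Suppose that $U\subseteq V$ is a signed sum of $s\leq L^j/\ell^3$ edges of $H_j$, and that $|Z|\leq L^j/2$. Then $U$ has an absorber in $V_j\setminus Z$ of size at most $\ell^3s$.
\end{lemma}

\begin{proof}
For each vertex $v$, pair its positive occurrences in the sum with its negative ones, leaving one occurrence unpaired if $v\in U$. For each pair choose a fresh edge of $H_j$ through $v$. Consider a term $\pm e$ with $p\geq1$ paired occurrences, and let $f_1,\ldots,f_p$ be the corresponding edges. Choose edges $g_1,\ldots,g_{p-1}$ of $H_j$ on new vertices, and replace the term by the \emph{pieces}
$$\pm(e-f_1-\cdots-f_p+g_1+\cdots+g_{p-1}),\quad \mp g_1,\ \ldots,\ \mp g_{p-1}.$$
A term with $p=0$ is itself a piece. All new vertices are chosen outside $Z$.

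The pieces sum to $U$. Each vertex of $U$ is in the support of one piece, and each other vertex is in the support of none or of two. Each piece is either a signed edge, which is its own trade, or a balanced vector with a trade of size at most $2k$. By Lemma \ref{robust} we can give the latter pieces trades of size at most $\ell^2$, one at a time, with inner vertices avoiding $Z$, all supports, and the earlier trades. The union of all these trades is a trade for $U$, and its inner vertices form the absorber.
\end{proof}

\subsection{An abelian group associated with $H$}

Given a homomorphism $\Delta$ on $\mathbb Z^V$, we call $\Delta(U)$ the \emph{error} of $U\subseteq V$, and write $\Delta(M)=\Delta(V(M))$ for a matching $M$. We let $\Sigma_j(s)$ be the set of signed sums of at most $s$ errors of edges of $H_j$.

\begin{lemma}\label{group}
There are an abelian group $\hat\Gamma$ of order at most $2^{\ell^2}$, a surjective homomorphism $\Delta:\mathbb Z^V\to\hat\Gamma$, and vertices $v_0,\ldots,v_d\in V_J$ with the following properties, where $\Gamma$ is the subgroup generated by the elements $\Delta(v_i-v_0)$.
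\begin{enumerate}[(a)]
\item If $k$ divides the sum of the coordinates of $w$, then $\Delta(w)\in\Gamma$. Every element of $\Gamma$ is a signed sum of $O(\ell^2)$ of the elements $\Delta(v_i-v_0)$.
\item If $w$ is supported on $V_j$ and $\Delta(w)=0$, then $w$ is a signed sum of $O(\ell^2\|w\|_1)$ edges of $H_j$.
\item $|\Sigma_J(\ell^3)|\geq|\Gamma|/(2n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|w|_*\leq\infty$ be the least $s$ such that $w$ is a signed sum of $s$ edges of $H_J$. We claim that every balanced $w$ supported on $V_J$ satisfies
\begin{equation}\label{eq:normal}
|w-(u-u')|_*\leq2\|w\|_1\quad\text{for at least $n/2$ pairs }(u,u')\in V_J^2.
\end{equation}
This is clear for $w=0$. By induction, it is enough to reduce $(v-v')+(a-b)$ to $n/2$ such pairs using four edges. Take a random $(k-2)$-set $Q$ and a random $(k-3)$-set $Q'$. Draw $u'$ from $T_Q(v,\cdot)$, $u_1$ from $T_Q(v',\cdot)$, $u_2$ from $T_{Q'\cup\{a\}}(u_1,\cdot)$, and $u$ from $T_{Q'\cup\{b\}}(u_2,\cdot)$. The alternating sum of the four edges is $v-v'+a-b-(u-u')$. Each of the four drawn vertices takes each value with probability at most $(1+o(1))/n$. So with probability $1-o(1)$ the procedure succeeds inside $V_J$, and $u'$ takes at least $n/2$ values on this event.

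Fix $v_0\in V_J$. Choose a maximal family $g_i=v_i-v_0$, $1\leq i\leq d$, with $v_i\in V_J$, such that every non-trivial $\{0,\pm1\}$-combination $w$ of them has $|w|_*>24\ell$. Then $d<3\ell$, since otherwise two subset sums of $g_1,\ldots,g_{3\ell}$ would share a pair in \eqref{eq:normal}. By maximality and \eqref{eq:normal}, for every balanced $w$ supported on $V_J$ there is $\pi(w)=\sum\alpha_ig_i$ with $\sum|\alpha_i|\leq2d$ and $|w-\pi(w)|_*\leq2\|w\|_1+48\ell$.

Fix an edge $e_0$ of $H_J$, and for each $v\in X_J$ an edge $e_v$ meeting $X_J$ only in $v$. Let $\Lambda\subseteq\mathbb Z^V$ be generated by $e_0$ and the vectors
\begin{align*}
z_i&=3dg_i-\pi(3dg_i)&&(1\leq i\leq d),\\
z_v&=v-v_0-\pi(v-v_0)&&(v\in V_J\setminus\{v_0,\ldots,v_d\}),\\
z_v&=v-v_0-\pi(v-v_0-e_v+e_0)&&(v\in X_J).
\end{align*}
Let $\Delta$ be the quotient map onto $\hat\Gamma=\mathbb Z^V/\Lambda$.

The generators $z_v$ and $e_0$ give the first part of (a). If $\sum\alpha_ig_i$ has some $|\alpha_i|\geq3d$, then adding $\pm z_i$ decreases $\sum|\alpha_i|$. So every element of $\Gamma$ has a representative with all $|\alpha_i|<3d$. This gives the rest of (a) and the bound on $|\hat\Gamma|$.

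For (b), write $w\in\Lambda$ in terms of the generators. The coefficient $\alpha$ of $e_0$ is $\sum_vw(v)/k$, and that of $z_v$ is $w(v)-\alpha e_0(v)$. What remains is a vector $\sum\alpha_iz_i$ of norm $O(\ell\|w\|_1)$. Its norm is also at least $(3d-2d)\sum|\alpha_i|$. So we use $O(\ell\|w\|_1)$ generators, counted with multiplicity. Each is a signed sum of $O(\ell)$ edges, which lie in $H_J$ or are of the form $e_v$ with $w(v)\neq0$. All these edges lie in $H_j$.

By (a) and \eqref{eq:normal}, the at most $n^2$ sets $\Delta(u-u')+\Sigma_J(\ell^3)$ cover every element of $\Gamma$ at least $n/2$ times. This proves (c).
\end{proof}

We fix this group, and define the \emph{label} of a vertex by $\phi(v)=\Delta(v-v_0)\in\Gamma$. With $c=-k\Delta(v_0)\in\Gamma$, every edge satisfies $\Delta(e)=\sum_{v\in e}\phi(v)-c$. Lemmas \ref{lattice} and \ref{group}(b) give the following.

\begin{corollary}\label{private}
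Let $U\subseteq V_J$ satisfy $\Delta(U)\in\Sigma_j(s)$ and $\ell^6(s+|U|)\leq L^j$, and let $|Z|\leq L^j/2$. Then $U$ has an absorber in $V_j\setminus Z$ of size at most $\ell^6(s+|U|)$.
\end{corollary}

\subsection{Absorbing all sets of small error}

A \emph{token} of value $\gamma\in\hat\Gamma$ is a set $P\subseteq V_J$ with $|P|\leq\ell^3$ and $\Delta(P)-\gamma\in\Sigma_J(\ell^3)$. Every $\gamma$ has a token avoiding any given set of $o(n)$ vertices. Indeed, take a vector $w$ on $V_J$ with $\Delta(w)=\gamma$ and $\|w\|_1=O(\ell^2)$. Cancel each of its positive occurrences by subtracting a fresh edge of $H_J$, and then cancel each negative occurrence by adding one.

\begin{lemma}\label{omni}
Let $R\subseteq V_J$ with $|R|\leq n^{1-\varepsilon}$, and let $|Z|\leq L^J/4$. There is $W\subseteq V_J\setminus(R\cup Z)$ with $|W|\leq n^{1-\varepsilon/2}$ which is an absorber for every $U\subseteq R$ with $\Delta(U)\in\Sigma_J(n^{1-\varepsilon})$.
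\end{lemma}

\begin{proof}
All tokens and absorbers below are chosen in $V_J$, disjoint from $R\cup Z$ and from each other. The absorbers come from Corollary \ref{private}.

Let $P_1,\ldots,P_t$ be disjoint tokens of values $\gamma_1,\ldots,\gamma_t$, where $t\leq\ell^3$, and let $s\leq n^{1-\varepsilon}$. Call $I\subseteq[t]$ \emph{admissible} if $\sum_{i\in I}\gamma_i\in\Sigma_J(s)$. We first build a set of size $L^{O(1)}(s+1)$ which is an absorber for $\bigcup_{i\in I}P_i$ for all admissible $I$. We call it an \emph{$s$-gate}.

Let $\mathcal B$ be a maximal dissociated family of admissible sets, viewed in $\mathbb Z^t$. Since $2^{|\mathcal B|}\leq(|\mathcal B|+1)^t$, we have $|\mathcal B|\leq\ell^4$. For $i\in B\in\mathcal B$ take new tokens $P^\pm_{B,i}$ of values $\pm\gamma_i$. The gate consists of these tokens, and of an absorber for each set of one of the forms
$$\bigcup_{i\in B}P^+_{B,i},\qquad\bigcup_{i\in B}P^-_{B,i},\qquad P_i\cup P^-_{B,i},\qquad P^+_{B,i}\cup P^-_{B',i}.$$
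Given an admissible $I$, write $I=\sum\alpha_BB$ with $\alpha_B\in\{0,\pm1\}$. Absorb $\bigcup_iP^+_{B,i}$ when $\alpha_B=1$, and $\bigcup_iP^-_{B,i}$ when $\alpha_B=-1$. For each $i$ there remain equally many positive and negative tokens, where $P_i$ counts as positive if $i\in I$. We absorb them in pairs.

Now let $R=\{x_1,\ldots,x_m\}$, and regard $\{x_i\}$ as a token of value $\Delta(x_i)$. A \emph{register} consists of tokens of values $\gamma$ and $-\gamma$ for each $\gamma$ in a maximal dissociated subset of $\hat\Gamma$. It has at most $2\ell^2$ tokens and total value zero, and every element of $\hat\Gamma$ is the total value of some of its tokens. Let $W$ consist of registers $\mathcal R_0,\ldots,\mathcal R_m$, of a $0$-gate for $\mathcal R_{i-1}\cup\mathcal R_i\cup\{\{x_i\}\}$ for each $1\leq i\leq m$, and of an $n^{1-\varepsilon}$-gate for $\mathcal R_m$.

Given $U$, we use the $i$th gate to absorb what is left of $\mathcal R_{i-1}$, the vertex $x_i$ if it lies in $U$, and tokens of $\mathcal R_i$ which bring the total value to zero. By induction, what is left of $\mathcal R_i$ has total value $\Delta(U\cap\{x_1,\ldots,x_i\})$. So the last gate absorbs what is left of $\mathcal R_m$.
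\end{proof}

\subsection{Norms and the distribution of labels}

For $v\in V_1$ let $\eta_v=L^{-j}$, where $j$ is the largest level with $v\in V_j$. For an edge $e$ of $H_1$ let $\eta_e=\max_{v\in e}\eta_v$. Then
\begin{equation}\label{eq:eta}
\sum_{v\in V_1}\eta_v\leq JL^2+nL^{-J}\leq2L^3.
\end{equation}
Let $\Gamma_j\subseteq\Gamma$ be the subgroup generated by the errors of the edges of $H_j$. For $\gamma\in\Gamma$, let $\|\gamma\|_j$ be the minimum of $\sum_i\eta_{e_i}$ over all expressions $\gamma=\sum_i\pm\Delta(e_i)$ with $e_i\in H_j$. It is infinite outside $\Gamma_j$, and non-decreasing in $j$. Let $B_j(r)=\{\gamma:\|\gamma\|_j\leq r\}$, and let $\beta_j(r)$ be its density in $\Gamma$. The level $j$ is \emph{saturated} if $B_j(L^{-2})=\Gamma_j$.

\begin{lemma}\label{growth}
If $j<J$, $L^{-j}\leq r\leq r'$ and $B_j(r')\neq\Gamma_j$, then $\beta_j(r')\geq\frac{r'}{10r}\beta_j(r)$ and $\beta_j(r')\geq\frac{r'L^j}{20n}$.
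\end{lemma}

\begin{proof}
For the first inequality we may assume that $r'\geq10r$. Write an element of $\Gamma_j\setminus B_j(r')$ as a signed sum of errors. The norms of consecutive partial sums differ by at most $r$. So for each $0\leq i\leq(r'-2r)/(4r)$, some partial sum has norm in $[4ri,4ri+r]$. The balls of radius $r$ around these points are disjoint and lie in $B_j(r')$. For the second inequality take $r=L^{-j}$ and use Lemma \ref{group}(c).
\end{proof}

Call $f:\Gamma\to[0,1]$ \emph{$b$-smooth} if $|f(\gamma+\delta)-f(\gamma)|\leq L^b\|\delta\|_b$ for all $\gamma,\delta$. Any such function which is constant on the cosets of $\Gamma_b$ is $b$-smooth. For a $(k-2)$-set $Q$ we write $g_Q=c-\sum_{v\in Q}\phi(v)$.

\begin{lemma}\label{discrepancy}
If $f$ is $b$-smooth, then $\left|\sum_{v\in V_b}f(\phi(v))-n\bar f\right|\leq L^{b+4}$.
\end{lemma}

\begin{proof}
Let $Q\subseteq V_J$ be a $(k-2)$-set. If $e=Q\cup\{u,v\}$ is an edge of $H_b$, then $\phi(u)=g_Q-\phi(v)+\Delta(e)$ and $\|\Delta(e)\|_b\leq\eta_u+\eta_v$. Summing with weights $T_Q(u,v)$ and using \eqref{eq:eta}, we obtain
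$$\sum_{u\in V_b}f(\phi(u))=\sum_{v\in V_b}f(g_Q-\phi(v))+O(|X_b|+L^{b+3}).$$
So reflecting $f$ changes the sum by $O(L^{b+3})$, and it preserves smoothness. The reflections given by $Q'\cup\{v_0\}$ and $Q'\cup\{v_i\}$ compose to a translation by $\pm\phi(v_i)$. By Lemma \ref{group}(a), every translation of $f$ therefore changes the sum by $O(\ell^2L^{b+3})$. The average over all translations is $|V_b|\bar f$.
\end{proof}

The goal of the rest of this section is to find a set of the following kind. Here and below $C=C(k)$ is a sufficiently large constant. The levels called $b$ are bounded by an absolute constant, and $C$ is chosen after this bound.

\begin{definition}
A set $Y\subseteq V$ is \emph{$a$-flexible} if for every $\sigma\in\Gamma$, and every $Z\subseteq V\setminus Y$ with $|Z|\leq nL^{-C}$, there is a matching $M$ of $|Y|$ edges which covers $Y$, avoids $Z$, and satisfies $\|\Delta(M)-\sigma\|_a\leq L^{-2}$.
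\end{definition}

\subsection{Small quotients}\label{sec:small}

Fix a level $b$. For $x\in X_b$, an \emph{$x$-edge} is an edge $e$ with $e\cap X_b=\{x\}$. Its \emph{type} is $\phi(x)-\Delta(e)$, the label that $x$ would need for $e$ to have no error. A family of such edges is \emph{disjoint} if they are pairwise disjoint outside $X_b$.

Let $K\supseteq\Gamma_b$ be a subgroup, and regard labels and types as elements of $G=\Gamma/K$. Let $n_y$ be the number of vertices of $V_b$ with label $y$. For a $(k-2)$-set $Q\subseteq V_b$, let $Q_y$ be the number of its vertices with label $y$. Let $s_{Q,x}(y)$ be $1/\lambda$ times the number of $x$-edges of type $y$ containing $Q$, so that $\sum_ys_{Q,x}(y)\leq1$. Whenever $y+z=g_Q$, we have
\begin{equation}\label{eq:link}
n_y-Q_y+\sum_{x\in X_b}s_{Q,x}(y)=n_z-Q_z+\sum_{x\in X_b}s_{Q,x}(z).
\end{equation}
Indeed, the edges of $H_b$ have no error in $G$. So the sum of $T_Q(u,v)$ over $u,v\in V_b$ with labels $y,z$ equals $n_y-Q_y-\sum_xs_{Q,x}(z)$, and it is symmetric in $y$ and $z$.

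\begin{lemma}\label{small}
Let $L^{b+1}\leq m\leq L^{O(1)}$ and $|Z|\leq nm^{-k-4}$. There are non-empty families $\mathcal C_x$ of $x$-edges, $x\in X_b$, with the following properties. Their union is disjoint, avoids $Z\setminus X_b$, and has size $L^{O(1)}$. Moreover, $\sum_x\Delta(\mathcal C_x)+K=\Gamma$ for every subgroup $K\supseteq\Gamma_b$ of index at most $m$, where $\Delta(\mathcal C_x)$ is the set of errors of the edges in $\mathcal C_x$.
\end{lemma}

\begin{proof}
Let $\theta=m^{-k-3}$, and fix such a $K$. Let $P_x\subseteq G$ be the set of \emph{popular} types, meaning those $y$ for which at least a $\theta$-fraction of the edges through $x$ are $x$-edges of type $y$. It is non-empty. We claim that
\begin{equation}\label{eq:popular}
\sum_{x\in X_b}(|P_x|-1)\geq|G|-1.
\end{equation}
Let $n'_y=n_y+|\{x:P_x=\{y\}\}|$, and let $d_y$ be the number of $x$ with $y\in P_x$ and $|P_x|\geq2$.

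Given $y\neq z$, choose a random tuple $Q$ of distinct vertices of $V_b$, of which the first $k-3$ have label $y$ and the last has label $c-(k-2)y-z$. Then $g_Q=y+z$. By Lemma \ref{discrepancy} every label is carried by $(1+o(1))n/|G|$ vertices, so these tuples form at least an $m^{-k}$-fraction of all tuples. Hence the unpopular types contribute at most $\theta m^k|X_b||G|=o(1)$ in total to the expectations $\mathbb E\,s_{Q,x}(\cdot)$. Edges with two vertices in $X_b$ are similarly negligible by (U), so $\sum_x(1-\sum_{y'}\mathbb E\,s_{Q,x}(y'))=o(1)$. Taking expectations in \eqref{eq:link} and rounding to integers gives
$$d_y\geq n'_z-n'_y+Q_y-Q_z.$$
Here $Q_y\geq k-3$ and $Q_z\leq1$.

Suppose that $d_y,d_z\leq1$ for some $y\neq z$, say with $n'_z\geq n'_y$. The inequality then forces $k=5$, $n'_z=n'_y$ and $Q_z=1$, that is, $3y+2z=c$. By symmetry also $3z+2y=c$, so $y=z$, a contradiction. Thus $d_y\geq2$ for all but at most one $y$. This proves \eqref{eq:popular}, as its left side is at least $\frac12\sum_yd_y$.

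Now sample $\lceil L/\theta\rceil$ random edges through each $x$, and let $\mathcal C_x$ consist of those which are $x$-edges and avoid $Z\setminus X_b$. By (U), with high probability their union is disjoint. A given popular type is missed with probability at most $e^{-L/2}$, and $\Gamma$ has at most $2^{\ell^4}$ subgroups. So we may assume that every popular type is present for every $K$. Finally, given $K$, apply \eqref{eq:popular} to the stabilizer of $\sum_x\Delta(\mathcal C_x)+K$. By Theorem \ref{kneser}, this set is all of $\Gamma$.
\end{proof}

\subsection{Saturated levels}\label{sec:saturated}

\begin{lemma}\label{saturated}
If the level $b$ is saturated, then $X_b$ is $b$-flexible.
\end{lemma}

\begin{proof}
Let $Z$ be given. It is enough to attain every total error in $G=\Gamma/\Gamma_b$. Put $m=L^{b+5}$, and take families $\mathcal C_x$ from Lemma \ref{small} for subgroups of index at most $m^7$. We are done unless $|G|>m^7$, so assume this. Let $Z'$ consist of $Z$, $X_b$ and the vertices of these families. As $C$ is large, $|Z'|\leq nm^{-6k}$.

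By Lemma \ref{discrepancy}, $\sum_y|n_y-n/|G||\leq2L^{b+4}$. So $n_y\leq2n/m^7$ for all $y$. Also, if $q$ is an integer nearest to $n/|G|$, then all but at most $m$ labels have $n_y=q$. We call these labels \emph{regular}. The other labels cannot account for all vertices, so $q\geq1$.

Say that $x\in X_b$ \emph{serves} $u\notin Z'$ if there is an $x$-edge of type $\phi(u)$ through $u$, whose other $k-2$ vertices avoid $Z'$ and any further set of $k|X_b|$ vertices prescribed in advance. We claim that all but $n/m^2$ vertices have at least three servers.

Otherwise there is a set $U$ of at least $n/m^5$ vertices outside $Z'$, with regular labels, all of whose servers lie in a set $X'$ of size at most two. Let $Q=\{u_1,\ldots,u_{k-2}\}$ consist of random distinct vertices of $U$, and put $y_i=\phi(u_i)$. With probability $1-O(1/m)$, the $y_i$ are distinct, and each $g_Q-y_i$ is regular and differs from all of them. Indeed, each condition asks that a linear form in the $y_i$ avoid at most $m$ values, and since $k-2\geq3$, each form has a coefficient $\pm1$.

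For such $Q$, equation \eqref{eq:link} gives $\sum_xs_{Q,x}(y_i)\geq1$ for $i=1,2,3$. The vertices of $X'$ contribute at most $2$ to these three sums. By symmetry, some $x\notin X'$ therefore has $\mathbb E\,s_{Q,x}(y_1)\geq1/(4m)$. This is the probability that a random edge containing $Q\cup\{x\}$ is an $x$-edge of type $y_1$. By (U), this edge meets $Z'\setminus\{x\}$ with probability $O(m^{5k}|Z'|/n)=o(1/m)$. So we can fix $u_1$ such that, with conditional probability at least $1/(5m)$, the edge has type $y_1$ and avoids $Z'\setminus\{x\}$. Given $u_1$, it contains any other given vertex with probability $O(m^{5k}/n)$. Hence $x$ serves $u_1$, a contradiction.

Let $s=\lceil3|G|/m^2\rceil$. By the claim, for all but $s$ labels we can fix a vertex which has that label and at least three servers. Let $F_x$ be the set of labels whose vertex is served by $x$. Since $\sum_x|F_x|\geq3(|G|-s)$, there are distinct $x_1,x_2$ with $|F_{x_i}|\geq|G|/m\geq100s$.

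Choose $O_{x_1}\subseteq F_{x_1}$ of size $s$. Next choose $O_{x_2}\subseteq F_{x_2}\setminus O_{x_1}$ of size $10$ with $|O_{x_1}+O_{x_2}|\geq5s$. This can be done greedily, since on average a new translate of $O_{x_1}$ meets the earlier ones in at most $10s^2/(99s)$ points. Assign each of the other labels with a fixed vertex to a server different from $x_1$ and $x_2$, and let $O_x$ be the set of labels assigned to $x$. The sets $O_x$ are pairwise disjoint.

Put $A_x=(\phi(x)-O_x)\cup\Delta(\mathcal C_x)\subseteq G$, and let $K$ be the stabilizer of $\sum_xA_x$. Theorem \ref{kneser}, with $A_{x_1}+A_{x_2}$ as one summand, gives
$$|G|\geq5s+(|G|-2s-10)-m|K|.$$
So $K$ has index at most $m^3$, and $\sum_xA_x=G$ by the choice of the $\mathcal C_x$.

Finally, any choice of one element from each $A_x$ is realized by a matching. For the elements of $\Delta(\mathcal C_x)$ we use the corresponding edges. The remaining elements correspond to distinct served vertices, and we choose their edges greedily.
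\end{proof}

\subsection{The effect of repeated vertices}\label{sec:diagonal}

We next prove an approximate counterpart of these counts. Fix a level $b$ and a number $D\geq L^2$ with $D^{10}\leq L^b$, and put
$$\rho=D^4L^{-b},\qquad\rho'=D^4\rho.$$
Let $N:\Gamma\to[0,\infty]$ be even and subadditive, with $N\leq\|\cdot\|_b$. Write $B(r)=\{\gamma:N(\gamma)\leq r\}$ and $\beta(r)=\mu(B(r))$. We assume that
\begin{equation}\label{eq:assume}
\beta(r')\geq\frac{r'}{10r}\beta(r)\quad\text{for }\rho\leq r\leq r'\leq1/D,\qquad\text{and}\qquad\beta(\rho/2)\geq L^{3b}/n.
\end{equation}
Define
$$f=e^{-N/\rho},\qquad F=(f*f)/\overline{f^2},\qquad h=e^{-N/\rho'}.$$
The function $F$ detects nearly equal labels, and $h$ does so at a coarser scale.

\begin{lemma}\label{diagonal}
There are numbers $\tau_x\geq0$, $x\in X_b$, with the following properties.
\begin{enumerate}[(a)]
\item $\sum_{x\in X_b}(\tau_x-\bar F)\geq1-o(1)$.
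\item Let $g$ be $b$-smooth. Suppose that, apart from a $\theta$-fraction of the edges through $x$, the type $y$ of every $x$-edge satisfies $F(y-\gamma)\leq g(\gamma)$ for all $\gamma$. Then $\tau_x\leq\bar g+\theta/\bar h+o(L^{-b-1})$.
\item Let $Y\subseteq X_b$ satisfy $\sum_{x\in Y}\tau_x\geq0.8$, and let $|Z|\leq nL^{-2b}$. Then there are families $\mathcal D_x$ of $x$-edges, $x\in Y$, whose union is disjoint and avoids $Z\setminus X_b$, such that the following holds. For all non-empty sets $A_x\supseteq\Delta(\mathcal D_x)$ there is a subgroup $K\supseteq B(\rho)$ of index at most $2|Y|$ with
$$\sum_{x\in Y}A_x+K\subseteq\sum_{x\in Y}A_x+B(4|Y|L\rho').$$
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The three functions.} They are even and $b$-smooth, and $F(0)=1$. By \eqref{eq:assume}, each of $\overline{f^2}$, $\bar F$ and $\bar h$ is at least $L^{3b}/(9n)$. We have $F(\gamma)\leq n^{-9}$ if $N(\gamma)>L\rho$, and $h(\gamma)\leq n^{-9}$ if $N(\gamma)>L\rho'$. As $\bar h\geq\beta(\rho')/3$, assumption \eqref{eq:assume} also gives
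\begin{equation}\label{eq:means}
\bar F\leq2\beta(3L\rho),\qquad\beta(3L\rho)\leq30LD\rho,\qquad\beta(3L\rho)=o(\bar h).
\end{equation}
If $N(\delta)\leq\rho$, then $|f(\gamma+\delta)-f(\gamma)|\leq2f(\gamma)N(\delta)/\rho$. A second difference of $f*f$ is a convolution of two first differences of $f$. So for such $\delta$,
\begin{equation}\label{eq:differences}
|F(t+\delta)-F(t)|\leq\frac{2N(\delta)}\rho F(t),\qquad|F(t+\delta)+F(t-\delta)-2F(t)|\leq\frac{4N(\delta)^2}{\rho^2}F(t).
\end{equation}

Inside these functions we write $v$ for $\phi(v)$. Let $n_b=|V_b|$ and $E=L^{b+4}$. By Lemma \ref{discrepancy}, the sum over $V_b$ of a translate of $F$ is $n\bar F+O(E)=(1+O(L^{4-2b}))n\bar F$, and likewise for $h$. For double sums we have, uniformly in $\gamma$,
\begin{equation}\label{eq:double}
\sum_{u,v\in V_b}F(\gamma+u\pm v)=n_b^2\bar F+O\big(E^2/\overline{f^2}\big)=n_b^2\bar F+o(n).
\end{equation}
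Indeed, the left side is $1/\overline{f^2}$ times the mean over $z$ of $\sum_uf(\gamma+u-z)\cdot\sum_vf(z\pm v)$, and both factors stay within $O(E)$ of their mean $n_b\bar f$.

\emph{Proof of (a).} Let $\sum_e$ denote the sum over all ordered edges $e=(x_1,\ldots,x_k)$, each with weight $1/\lambda$. By (U), for a function of $k-1$ of the coordinates this is just the sum over all tuples of distinct vertices. Write $y=c-\phi(x_2)-\cdots-\phi(x_k)=\phi(x_1)-\Delta(e)$. Put $\Omega=n^{k-2}\bar h$ and
$$I_1=\sum_{e:\ x_1,\ldots,x_{k-1}\in V_b}F(x_1-x_2)h(x_2-x_3),\qquad I_2=\sum_{e:\ x_2,\ldots,x_k\in V_b}F(y-x_2)h(x_2-x_3).$$
Each is a sum of a function of $k-1$ coordinates. The important difference is that the terms $x_1=x_2$, on which $F=1$, are absent from $I_1$.

Let $S(v)=\sum_{u\in V_b}F(u-v)$, $S'(v)=\sum_{u\in V_b}h(u-v)$, and $\Theta=\sum_{v\in V_b}S'(v)=(1+o(1))n^2\bar h$. The quantities $S(v)-n_b\bar F$ and $S'(v)-n\bar h$ are $O(E)$, and the former sum to $o(n)$ by \eqref{eq:double}. Since $E^2=o(n\bar h)$, we get
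$$I_1\leq n_b^{k-4}\sum_{v\in V_b}S'(v)(S(v)-1)=n_b^{k-3}\bar F\Theta-(1+o(1))\Omega.$$
In $I_2$, first allow repeated vertices. Applying \eqref{eq:double} to $x_4$ and $x_5$ gives the total $n_b^{k-3}\bar F\Theta+o(\Omega)$. If two given variables are equal, then one of $x_3,\ldots,x_k$ is still free, as $k\geq5$. Summing over it shows that the tuples with a repetition contribute $O(n^{k-2}\bar F)=o(\Omega)$. Hence
\begin{equation}\label{eq:gap}
I_2-I_1\geq(1-o(1))\Omega.
\end{equation}

We now show that the edges of $H_b$ contribute $o(\Omega)$ to $I_2-I_1$. For such an edge put $t=\phi(x_1)-\phi(x_2)$, $\delta=\Delta(e)$ and $h_i=h(x_i-x_3)$. Together with the ordering in which $x_1$ and $x_2$ are exchanged, it contributes
$$\big(F(t-\delta)+F(t+\delta)-2F(t)\big)h_2+\big(F(t+\delta)-F(t)\big)(h_1-h_2).$$
Here $N(\delta)\leq\eta_e\leq L^{-b}$. Moreover, either $F(t)\leq n^{-9}$, or $N(t)\leq L\rho$ and then $|h_1-h_2|\leq2h_2L\rho/\rho'$. By \eqref{eq:differences}, the contribution is
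$$O\left(\eta_e\left(\frac{L^{-b}}{\rho^2}+\frac L{\rho'}\right)F(t)h_2+n^{-9}\right).$$
For each vertex $v$ and each $i$, the sum of $F(t)h_2$ over the ordered edges of $H_b$ with $x_i=v$ is $O(\bar F\Omega)$, because at most $4\leq k-1$ coordinates are involved. By \eqref{eq:eta} and \eqref{eq:means}, the total contribution is therefore
$$O\left(L^3\cdot LD\rho\cdot\left(\frac{L^{-b}}{\rho^2}+\frac L{\rho'}\right)\right)\Omega+o(\Omega)=O(L^5/D^3)\Omega+o(\Omega)=o(\Omega).$$

For $x\in X_b$, let $\tau_x\Omega$ be the part of $I_2$ with $x_1=x$, and let $\tau'_x\Omega$ be the part of $I_1$ with $x_k=x$. By \eqref{eq:gap}, $\sum_x(\tau_x-\tau'_x)\geq1-o(1)$. If we drop the conditions on $x_4,\ldots,x_{k-1}$ from $\tau'_x$, then (U) gives the value $\bar F+O(L^{4-2b})$. Bounding $F$ by $1$ and using (U) again, the terms added in this way amount to $O(|X_b|/n)$. This proves (a).

\emph{Proof of (b).} The edges counted by $\tau_x$ are the $x$-edges, and $y$ is their type. So by (U),
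$$\tau_x\Omega\leq n^{k-4}(n\bar g+E)(n\bar h+E)+\theta n^{k-2}.$$

\emph{Proof of (c).} Choose the families $\mathcal D_x$ to be maximal, subject to their union being disjoint and avoiding $Z\setminus X_b$, and to the types within each family being at distance more than $\rho$ from each other. Each family has at most $1/\beta(\rho/2)\leq nL^{-3b}$ edges. Let $Z'$ consist of the vertices of $V_b$ which lie in $Z$ or in these edges, so that $|Z'|=O(nL^{1-2b})$. Let $T_x$ be the set of types in $\mathcal D_x$. By maximality, every $x$-edge avoiding $Z'$ has its type in $T_x+B(\rho)$.

By symmetry, $2\tau_x\Omega$ is the sum of $(F(y-x_2)+F(y-x_3))h(x_2-x_3)$ over the ordered $x$-edges with $x_1=x$. By (U), those meeting $Z'$ contribute $O(\Omega|Z'|/n)$. For the others, the summand is at most
$$\mathbf 1[\phi(x_2)\in T_x+B(2L\rho')]\cdot\big(h(x_2-x_3)+\mathbf 1[N(x_2-x_3)\leq2L\rho]\big)+2n^{-9}.$$
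For any $A\subseteq\Gamma$, at most $n\mu(A+B(\rho))+E$ vertices of $V_b$ have labels in $A$. This follows by applying Lemma \ref{discrepancy} to $\max\{0,1-\operatorname{dist}_N(\cdot,A)/\rho\}$. Using this for $x_3$ and then for $x_2$, together with \eqref{eq:means}, we obtain
$$2\tau_x\leq(1+o(1))\mu(T_x+B(3L\rho'))+o(L^{-b-1}).$$
Therefore $\sum_{x\in Y}\mu(A_x+B(3L\rho'))\geq1.5$.

Apply Theorem \ref{kneser} to the sets $A_x+B(3L\rho')$ together with $|Y|$ copies of $B(\rho)$. Their sum contains $\sum_xA_x$ and lies in $\sum_xA_x+B(4|Y|L\rho')$. Its stabilizer $K$ satisfies
$$1\geq1.5-|Y|\mu(K)+|Y|\big(\mu(B(\rho)+K)-\mu(K)\big).$$
This forces $B(\rho)\subseteq K$ and $\mu(K)\geq1/(2|Y|)$.
\end{proof}

\subsection{Existence of a flexible set}

To use Lemma \ref{diagonal}(c), we need most of the weight $\tau$ to lie on a set much smaller than $X_b$. This is easy when the balls are small. When they are large, we show that they essentially come from arcs of a circle. The first step is Bogolyubov's argument (see \cite{TV}). For $t\in\mathbb R/\mathbb Z$, we write $|t|$ for its distance from zero.

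\begin{lemma}\label{circle}
Suppose that the level $200$ is not saturated, and that $\beta_{200}(r)\geq rL^{-40}$ for $L^{-110}\leq r\leq L^{-2}$. Then there is a non-zero homomorphism $\xi:\Gamma_{200}\to\mathbb R/\mathbb Z$ such that $|\xi(\gamma)|\leq L^{30}\|\gamma\|_{200}$ for all $\gamma$, and such that $|\xi(\gamma)|\leq L^{-72}$ implies $\|\gamma\|_{200}\leq L^{-2}$.
\end{lemma}

\begin{proof}
We work in the group $\Gamma_{200}$, where densities are at least as large as in $\Gamma$, and we omit the subscript. Let $\mathcal X(T)$ be the set of homomorphisms $\chi$ to $\mathbb R/\mathbb Z$ with $|\chi(\Delta(e))|\leq T\eta_e$ for all $e\in H_{200}$. Each of them has $\cos(2\pi\chi)\geq1/2$ on the ball of radius $1/(6T)$. Parseval's identity for this ball gives
\begin{equation}\label{eq:count}
|\mathcal X(T)|\leq24TL^{40}\leq TL^{41}\qquad\text{for }L^2\leq T\leq L^{103}.
\end{equation}

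Let $f(\gamma)=\exp(-L^4\|\gamma\|)$, so that $\bar f\geq L^{-45}$ and $\hat f$ is real. Translating $f$ by $\Delta(e)$ changes it by at most $2L^4\eta_ef$. Hence every $\chi$ with $|\hat f(\chi)|\geq L^{-23}\bar f$ lies in $\mathcal X(L^{30})$. The other $\chi$ contribute at most $L^{-46}\bar f^3\leq\bar f^4/2$ to $\sum\hat f(\chi)^4$. So if $|\chi(\gamma)|\leq1/4$ for all $\chi\in\mathcal X(L^{30})$, then
$$\exp(-L^4\|\gamma\|)\geq(f*f*f*f)(\gamma)=\sum_\chi\hat f(\chi)^4\cos(2\pi\chi(\gamma))\geq\bar f^4/2,$$
and thus $\|\gamma\|\leq L^{-2}$. In particular $\mathcal X(L^{30})\neq\{0\}$, as the level is not saturated.

Identify $\chi\in\mathcal X(L^{103})$ with the real vector $(\chi(\Delta(e))/\eta_e)_e$, using the representatives nearest to zero. This is injective. As $\eta_e\leq L^{-200}$, it respects all integer combinations whose supremum norm is at most $L^{103}$. If two elements of $\mathcal X(L^{30})$ were linearly independent, their combinations with coefficients in $\{1,\ldots,L^{72}\}$ would give $L^{144}$ elements of $\mathcal X(2L^{102})$, contrary to \eqref{eq:count}.

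So $\mathcal X(L^{30})$ lies on a line. Let $\xi$ be a shortest non-zero element. By division with remainder every element is $m\xi$ for an integer $m$, and $|m|\leq L^{71}$ by \eqref{eq:count}. The lemma follows.
\end{proof}

\begin{lemma}\label{flexible}
There are a level $200\leq a\leq C$ and a set $Y$ with $X_a\subseteq Y\subseteq X_C$ such that the following holds. Among any ten disjoint subsets of $V_a$ there is one, $S$, for which $Y\setminus S$ is $a$-flexible.
\end{lemma}

\begin{proof}
Put $a_i=200+400i$ for $0\leq i\leq1000$, and let $a^*=a_{1000}$ and $j_0=4(a^*+30)$. If some level $b$ with $200\leq b\leq j_0$ is saturated, then take $a=b$ and $Y=X_b$, and apply Lemma \ref{saturated}. So assume that none is. Lemma \ref{growth} at level $j_0$ then gives the second condition of \eqref{eq:assume} for every $b\leq a^*+30$. We distinguish between two cases.

\medskip
\emph{Case 1: $\beta_{a^*}(3L^{-a^*})\leq L^{-a^*-32}$.} We show that $X_b$ is $b$-flexible for $b=a^*+30$. Apply Lemma \ref{diagonal} with $N=\|\cdot\|_b$ and $D=L^2$, so that $\rho=L^{8-b}$ and $\rho'=L^{16-b}$. The first condition of \eqref{eq:assume} holds by Lemma \ref{growth}.

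If $x\in X_b\setminus X_{a^*}$, then the type $y$ of every $x$-edge satisfies $\|y-\phi(x)\|_{a^*}\leq L^{-a^*}$. So part (b) applies with $\theta=0$ and
$$g(\gamma)=\max\big\{n^{-9},\ \min\{1,\ 3-L^{a^*}\|\gamma-\phi(x)\|_{a^*}\}\big\},$$
and gives $\tau_x=o(L^{-b-1})$. By part (a), $\sum_{x\in X_{a^*}}\tau_x\geq0.8$.

Given $Z$, take families $\mathcal C_x$, $x\in X_b$, from Lemma \ref{small} with $m=L^{b+1}$. Then take families $\mathcal D_x$, $x\in X_{a^*}$, from part (c), avoiding $Z$ and the earlier edges outside $X_b$. Let $A_x$ be the set of errors of all the chosen $x$-edges. The subgroup $K$ in part (c) contains $\Gamma_b$ and has index at most $m$, so $\sum_{x\in X_b}A_x+K=\Gamma$. As $4|X_{a^*}|L\rho'\leq L^{-2}$, it follows that $\sum_{x\in X_b}A_x+B_b(L^{-2})=\Gamma$, as required.

\medskip
\emph{Case 2: $\beta_{a^*}(3L^{-a^*})>L^{-a^*-32}$.} Here we take $a=200$. By Lemma \ref{growth}, we have $\beta_{200}(r)\geq\beta_{a^*}(r)\geq rL^{-40}$ for $3L^{-a^*}\leq r\leq L^{-2}$. In particular, $\Gamma_{a^*}$ and $\Gamma_{200}$ have index at most $L^{42}$ in $\Gamma$. Let $\xi$ be given by Lemma \ref{circle}, and let $q$ be its order.

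For $e\in H_{200}$ we regard $\xi(\Delta(e))$ as a real number of absolute value at most $L^{-170}$. One of these numbers is non-zero, so $q\geq L^{170}$. Hence $\xi$ does not vanish on $\Gamma_{a^*}$. It is therefore non-zero on the error of some edge of $H_{a^*}$, and so $q\geq L^{a^*-30}$.

Let $\theta=L^{-3a^*}$, and let $d$ be the degree of a vertex in $H$. For $x\in X_{a^*}\setminus X_{200}$, list the numbers $\xi(\Delta(e))$ over all edges of $H_{200}$ through $x$. Let $I_x$ be the interval from the $\lceil\theta d\rceil$th smallest to the $\lceil\theta d\rceil$th largest, and let $w_x$ be its length.

First suppose that $\sum_xw_x\geq2$. Take $Y=X_{a^*}$, and choose $S$ so that the vertices outside $S$ still have $\sum w_x\geq1$. Given $Z$, take families $\mathcal C_x$, $x\in X_{200}$, from Lemma \ref{small} with $m=L^{201}$, avoiding $Z$ and $X_{a^*}\setminus X_{200}$. For each other $x\in Y\setminus S$, choose one edge among the $\lceil\theta d\rceil$ lowest and one among the $\lceil\theta d\rceil$ highest. Since $C$ is large, (U) allows us to take their other vertices to be new and outside $Z\cup X_{a^*}$.

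Given $\sigma$, choose edges from the $\mathcal C_x$ whose total error is $\sigma$ modulo $\Gamma_{200}$, and add all the low edges to get a matching $M$. Now replace the low edges by the high ones, one at a time. Then $\xi(\Delta(M)-\sigma)$ travels around the whole circle in steps of length at most $2L^{-170}$. At some point it is within $L^{-72}$ of zero, and we are done by Lemma \ref{circle}.

Now suppose that $\sum_xw_x<2$. Choose $i$ such that the sum of $w_x$ over $X_{a_{i+1}}\setminus X_{a_i}$ is at most $1/500$, and put $Y=X_{a_i}$ and $b=a_{i+1}$. Apply Lemma \ref{diagonal} with $D=L^{31}$, with $N=L^{-30}|\xi|$ on $\Gamma_{200}$, and with $N=\infty$ elsewhere. Here $\rho=L^{124-b}$ and $\rho'=L^{248-b}$. For $r\leq1/D$ we have
$$\beta(r)=\mu(\Gamma_{200})\cdot\frac{2\lfloor L^{30}rq\rfloor+1}q,$$
and $L^{30}\rho q\geq L^{124}$. This gives the first condition of \eqref{eq:assume}, and also $\bar h\geq L^{-a^*}$. Summing geometric series gives $\bar F=\bar f^2/\overline{f^2}\leq5L^{30}\rho$.

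For $x\in X_b\setminus Y$, let $g(\gamma)$ be the maximum of $F(\phi(x)-\delta-\gamma)$ over all $\delta\in\Gamma_{200}$ with $\xi(\delta)\in I_x$. The function $F$ is invariant under $\ker\xi$, and $I_x$ is crossed in $w_xq$ steps of $N$-length $L^{-30}/q$. So by \eqref{eq:differences},
$$\bar g\leq\bar F+w_xq\cdot\frac{2L^{-30}}{q\rho}\bar F\leq\bar F+10w_x.$$
Part (b), with exceptional fraction $2\theta$, yields $\tau_x-\bar F\leq10w_x+o(L^{-b-1})$. By part (a), $\sum_{x\in Y}\tau_x\geq0.9$. Choose $S$ so that $\sum_{x\in Y\setminus S}\tau_x\geq0.8$.

Given $Z$, take families $\mathcal C_x$, $x\in X_{200}$, as before. Then take families $\mathcal D_x$, $x\in Y\setminus S$, from part (c), avoiding $Z$ and the earlier edges outside $X_b$. Let $A_x$ be the set of errors of all the edges chosen at $x$. The ball $B(\rho)$ generates $\Gamma_{200}$, so $\sum_xA_x+K=\Gamma$. Thus every $\sigma$ is attained up to an element of $B(4|Y|L\rho')$. On this ball $|\xi|\leq4L^{-120}$, so Lemma \ref{circle} completes the proof.
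\end{proof}

\section{Proof of Theorem \ref{main}}

We can now put everything together.

\begin{proof}
For $j\geq3$, a \emph{switch of level $j$} consists of tokens of values $\gamma$ and $-\gamma$, for each $\gamma$ in a maximal dissociated subset of $\Sigma_j(3L^{j-2})$, together with an absorber in $V_j$ for each token. All these sets are pairwise disjoint. A switch has at most $2\ell^2$ tokens, and every element of $\Sigma_j(3L^{j-2})$ is the total value of some of them. By Corollary \ref{private}, there is a switch of level $j$ on at most $L^{j-1}$ vertices which avoids any given set of $L^j/3$ vertices.

\emph{The low switches.} Let $a$ and $Y$ be given by Lemma \ref{flexible}, and put $C'=3C+8$. For $j=a,\ldots,C'$ in turn, build ten switches of level $j$, all disjoint. Group them into ten sets, each containing one switch of each level. Keep only the set $S$ selected by Lemma \ref{flexible}, and replace $Y$ by $Y\setminus S$. Now $Y$ is $a$-flexible.

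\emph{The high switches.} Put $j_1=J-C$ and $r=L^{-C-2}$. The switches of level above $j_1$ are too large to be avoided using flexibility, so we distinguish between two cases.
\begin{enumerate}[(i)]
\item If $B_{j_1}(r)=\Gamma_{j_1}$, then $\Gamma_{j_1}=\Sigma_{j_1}(L^{j_1-2})$. Put $Z_0=Y$ and $J'=j_1$.
\item Otherwise $\beta_{j_1}(r)\geq L^{-2C-6}$ by Lemma \ref{growth}. So $\Gamma$ is covered by at most $L^{2C+6}$ translates of $B_{j_1}(2r)$. For the center of each translate, take a matching given by flexibility which avoids $S\cup(X_{C'}\setminus Y)$. Let $Z_0$ be the set of the at most $kL^{3C+7}$ vertices of these matchings, and put $J'=J$.
\end{enumerate}
Build one switch of each level $C'<j\leq J'$, in increasing order, avoiding $Z_0$ and the earlier switches. In both cases, every element of $B_a(3L^{-2})$ is the total value of some tokens of our switches. To see this, group the terms of a cheapest signed sum by level, and in case (i) merge all levels from $j_1$ upwards. Let $A$ be the union of the absorbers of the switches.

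\emph{The reservoir.} Let $Z_1$ consist of $Z_0$ and the vertices of all switches, so that $|Z_1|\leq3L^{J-1}$. Every vertex lies in $\Omega(n)$ edges which are otherwise pairwise disjoint and contained in $V_J\setminus Z_1$. Take a random subset of $V_J\setminus Z_1$ of density $n^{-\varepsilon}/2$. By Chernoff's inequality, we obtain a set $R$ with $|R|\leq n^{1-\varepsilon}$ such that every vertex lies in at least $n^{1-1/(5k)}$ edges which are otherwise pairwise disjoint and contained in $R$. Hence any $O(n^{1-1/(4k)})$ vertices outside $R$ can be covered greedily, one at a time, by edges into $R$. Let $W$ be given by Lemma \ref{omni} for $R$ and $Z_1$.

\emph{An almost perfect matching.} Cover each vertex of $X_J$ which is neither in $Y$ nor in a switch by a fresh edge, whose other vertices lie in $V_J\setminus(Z_1\cup R\cup W)$. Then apply Lemma \ref{nibble} to the vertices outside these edges, $Y$, $R$, $W$ and the switches. Let $M_1$ be the matching formed in these two steps. As $k$ divides $n$, $|W|$ and $|A|$, the element
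$$\sigma=\Delta(V)-\Delta(W)-\Delta(A)-\Delta(M_1)$$
lies in $\Gamma$.

\emph{Correcting the error.} There is a matching $M$ of $|Y|$ edges covering $Y$, with $\|\Delta(M)-\sigma\|_a\leq2L^{-2}$, which avoids $R$, $W$, the switches, and the edges of $M_1$ that meet $X_{C'}$. In case (i) this follows from flexibility, as fewer than $nL^{-C}$ vertices are to be avoided. In case (ii) we take one of the matchings chosen in advance.

Add $M$ to $M_1$, and delete the at most $k|Y|$ edges of $M_1$ that it meets. Cover the vertices of $X_J$ freed in this way by edges into $R$, and call the resulting matching $M_2$. The deleted edges and these last edges all lie in $H_{C'}$, and $2k|Y|L^{-C'}\leq L^{-2}$. Therefore
$$\gamma=\Delta(V)-\Delta(W)-\Delta(A)-\Delta(M_2)$$
lies in $B_a(3L^{-2})$. Choose tokens of the switches with total value $\gamma$, and let $P$ be their union. Then $H[A\cup P]$ has a perfect matching.

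\emph{Absorption.} The vertices outside $R\cup W\cup A\cup P\cup V(M_2)$ all lie in $V_J$, and there are at most $2n^{1-1/(4k)}$ of them. Cover them by a matching $M_3$ of edges into the unused part of $R$, and let $U$ be what remains of $R$. Then
$$\Delta(U)=\gamma-\Delta(P)-\Delta(M_3)\in\Sigma_J(n^{1-\varepsilon}).$$
By the choice of $W$, the hypergraph $H[W\cup U]$ has a perfect matching. Together with $M_2$, $M_3$ and the perfect matching of $H[A\cup P]$, it forms a perfect matching of $H$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} N. Alon, J. H. Kim and J. Spencer, Nearly perfect matchings in regular simple hypergraphs, \emph{Israel J. Math.} 100 (1997).

\bibitem{Brouwer} A. E. Brouwer, On the size of a maximum transversal in a Steiner triple system, \emph{Canad. J. Math.} 33 (1981).

\bibitem{BH} D. Bryant and D. Horsley, Steiner triple systems without parallel classes, \emph{SIAM J. Discrete Math.} 29 (2015).

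\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{FH} A. Ferber and L. Hirschfeld, Co-degrees resilience for perfect matchings in random hypergraphs, \emph{Electron. J. Combin.} 27 (2020).

\bibitem{FK} A. Ferber and M. Kwan, Dirac-type theorems in random hypergraphs, \emph{J. Combin. Theory Ser. B} 155 (2022).

\bibitem{GK} S. Gould and T. Kelly, Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs, arXiv:2511.11375.

\bibitem{Janzer} O. Janzer, Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles, \emph{Israel J. Math.} 253 (2023).

\bibitem{KKMO} D. Y. Kang, D. K\"uhn, A. Methuku and D. Osthus, New bounds on the size of nearly perfect matchings in almost regular hypergraphs, arXiv:2010.04183.

\bibitem{Karp} R. M. Karp, Reducibility among combinatorial problems, in \emph{Complexity of Computer Computations}, Plenum, 1972.

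\bibitem{Keevash} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{KM} P. Keevash and R. Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} 233 (2015).

\bibitem{KPSY} P. Keevash, A. Pokrovskiy, B. Sudakov and L. Yepremyan, New bounds for Ryser's conjecture and related problems, arXiv:2005.00526.

\bibitem{Kneser} M. Kneser, Absch\"atzung der asymptotischen Dichte von Summenmengen, \emph{Math. Z.} 58 (1953).

\bibitem{KO} D. K\"uhn and D. Osthus, Matchings in hypergraphs of large minimum degree, \emph{J. Graph Theory} 51 (2006).

\bibitem{Kwan} M. Kwan, Almost all Steiner triple systems have perfect matchings, \emph{Proc. Lond. Math. Soc.} 121 (2020).

\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, \emph{Random Structures Algorithms} 17 (2000).

\bibitem{Montgomery} R. Montgomery, A proof of the Ryser--Brualdi--Stein conjecture for large even $n$, arXiv:2310.19779.

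\bibitem{MP} A. M\"uyesser and A. Pokrovskiy, A random Hall--Paige conjecture, arXiv:2204.09666.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A} 116 (2009).

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
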